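\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{definition}[equation]{Definition}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}

\def\bC{\mathbb{C}}\def\bR{\mathbb{R}}\def\bH{\mathbb{H}}
\def\fg{\mathfrak{g}}\def\fn{\mathfrak{n}}\def\fm{\mathfrak{m}}
\def\fp{\mathfrak{p}}\def\ft{\mathfrak{t}}
\def\cA{\mathcal{A}}\def\cB{\mathcal{B}}\def\cD{\mathcal{D}}
\def\cF{\mathcal{F}}\def\cK{\mathcal{K}}\def\cL{\mathcal{L}}
\def\cR{\mathcal{R}}\def\cV{\mathcal{V}}
\def\Ad{\mathrm{Ad}}\def\Aut{\mathrm{Aut}}\def\End{\mathrm{End}}
\def\Hom{\mathrm{Hom}}\def\loc{\mathrm{loc}}\def\dist{\mathrm{dist}}
\def\e{\varepsilon}\def\w{\omega}\def\ot{\otimes}\def\op{\oplus}

\begin{document}
\title{Sobolev rigidity of Carnot groups and Lie algebra cohomology}
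\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kleiner, M\"uller and Xie asked at which Sobolev exponent the rigidity of maps between Carnot groups breaks down. We consider maps whose Pansu differential is invertible almost everywhere. We prove that every such $W^{1,2}$ map between products of indecomposable nonabelian Carnot groups is a product map. On a large class of parabolic nilradicals, including the rigid Iwasawa groups of real rank at least three, every such $W^{1,1}$ map is an automorphism of the flag manifold.

For every $p<2$ we construct counterexamples on products of Heisenberg groups, on complex Heisenberg groups and on many rigid groups. In particular, the threshold for product rigidity is exactly $p=2$.

The rigidity proofs use Lie algebra cohomology; for flag manifolds we apply Kostant's theorem, as do Landsberg and Robles. The counterexamples are built from maps that factor through graphs.
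\end{abstract}
\maketitle

\section{Introduction}
\subsection{History and statement of the problem}

A Carnot group is a simply connected Lie group $N$ whose Lie algebra has a grading $\fn=\fn_1\op\cdots\op\fn_s$ and is generated by $\fn_1$. A smooth map that preserves the left-invariant distribution $\fn_1$ usually satisfies an overdetermined system, and repeated differentiation shows that it has a very special form \cite{Yam,CDKR,OW}. A Sobolev map $f$ cannot be differentiated repeatedly. It has only a {\it Pansu differential} $Df(x)$, a graded homomorphism defined almost everywhere. Since the work of Pansu \cite{Pansu} it has been a basic problem to decide how much of the smooth theory survives.

\begin{definition}
Let $N,N'$ be Carnot groups and let $U\subset N$ be open and connected.
\begin{list}{$\circ$}{\setlength{\leftmargin}{15pt}}
\item A map $f\in W^{1,p}_\loc(U,N')$ is \emph{nondegenerate} if $Df(x)$ is an isomorphism for almost every $x$.
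\item The group $N$ is \emph{rigid} if the smooth vector fields on $U$ whose flows preserve $\fn_1$ form a finite dimensional space.
\end{list}
\end{definition}

\noindent{\it Remark.} A nondegenerate map is not assumed to be continuous, injective, orientation preserving or of bounded distortion.
\smallskip

Let $\nu=\sum i\dim\fn_i$ be the homogeneous dimension. Write $\bH_m$ and $\bH_m^\bC$ for the real and complex Heisenberg groups of dimension $2m+1$. Kleiner, M\"uller and Xie proved three rigidity theorems for nondegenerate maps with $p>\nu$. Such maps respect product decompositions \cite{KMX1}. On $\bH^\bC_m$ they are holomorphic or antiholomorphic \cite{KMX1}. On the Iwasawa group of $SL_n$, $n\ge4$, they are automorphisms of the flag manifold \cite{KMX3}.

The exponents were lowered in \cite{KMX2}. For products it suffices that $p\ge\nu_i-1$ for each repeated factor, $\nu_i$ being its homogeneous dimension. For $\bH_1\times\bH_1$ this means $p\ge3$. The bound improves to $p\ge2$ when all factors are complex Heisenberg groups or groups $\bH_m$ with $m\ge2$. For $\bH^\bC_m$ it suffices that $p\ge 2m+1$. The introduction of \cite{KMX2} ends with a list of open questions, of which we take up the first two.
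\begin{itemize}
\item[(Q1)] What is the exponent threshold between rigidity and flexibility in these results? In particular, for which $p$ must a nondegenerate map of $\bH_1\times\bH_1$ be a product, and are there counterexamples for $p=1$?
\item[(Q2)] For which $p$ is a nondegenerate map of a rigid group smooth?
\end{itemize}
The Euclidean analogue of the product question was answered by Kleiner, M\"uller, Sz\'ekelyhidi and Xie \cite{KMSX1,KMSX2}. For rigid groups, Lelmi \cite{Lelmi} proved that $C^1$ contact maps are smooth, and Austin \cite{Austin} did so for the $(2,3,5)$ distribution.

\subsection{Results}

\begin{theorem}\label{prodthm}
Let $N=\prod N^a$ and $N'=\prod N'^j$ be products of nonabelian Carnot groups, none of which is itself a nontrivial product of Carnot groups. Let $U=\prod U_a$, with $U_a\subset N^a$ open and connected. Then every nondegenerate $f\in W^{1,2}_\loc(U,N')$ agrees almost everywhere with a product map, up to a permutation of the factors.
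\end{theorem}

\begin{theorem}\label{cxthm}
Let $\fn$ be a nonabelian complex Carnot algebra, regarded as a real one, and assume that each of its graded automorphisms is $\bC$-linear or antilinear. Let $w$ be the lowest degree in which the complex cohomology $H^2(\fn)$ is nonzero. If
$$p\ge2\quad\text{and}\quad p>\frac{w\nu}{\nu+w-1}\,,$$
then every nondegenerate $f\in W^{1,p}_\loc(U,N)$ agrees almost everywhere with a holomorphic or antiholomorphic map.
\end{theorem}

\noindent
Both theorems are proved in \S\ref{h2sect}. Theorem \ref{cxthm} applies to $\bH_m^\bC$, by \cite{RR}. For $m\ge2$ we have $w=2$ and the condition is $p\ge2$. For $m=1$ we have $w=3$, $\nu=8$, and the condition is $p>12/5$.

Now let $\fg$ be a real simple Lie algebra and $I$ a nonempty set of simple restricted roots. Let $\fn$ be the corresponding nilradical and $\cF$ the flag manifold, which contains $N$ as an open cell (\S\ref{gradsect}). Call $I$ {\it transitive} if the automorphisms of the restricted Dynkin diagram that preserve $I$ act transitively on it.

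\begin{theorem}\label{flagthm}
Assume that $N$ is rigid and that $I$ is not transitive. Then every nondegenerate $f\in W^{1,1}_\loc(U,N)$ agrees almost everywhere with the transformation of $\cF$ induced by an automorphism of $\fg$. If $f$ is continuous, or if $\fg$ is split, then $f$ is smooth.
\end{theorem}

\noindent
Theorem \ref{flagthm} is proved in \S\ref{flagsect} and \S\ref{splitsect}. It covers every rigid Iwasawa group whose restricted root system has rank at least two and is not $A_2$. For $SL_n$, $n\ge4$, it lowers the exponent of \cite{KMX3} to $p=1$.

Write $\Aut(\fn)$ for the group of graded automorphisms and $\overline{\Aut}(\fn)$ for its closure in the set $\End(\fn)$ of graded endomorphisms.

\begin{theorem}\label{flexthm}
Let $N$ be a nonabelian Carnot group. Assume either that
\begin{itemize}
\item[(a)] $\Aut(\fn)$ acts irreducibly on $\fn_1$, and some element of $\overline{\Aut}(\fn)$ has rank one on $\fn_1$; or that
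\item[(b)] $N=\bH^\bC_m$.
\end{itemize}
Let $1\le p<2$ and $A_1,A_2\in\Aut(\fn)$. Then there is a nondegenerate $f\in W^{1,p}(B,N)$, on the unit ball $B$, such that every neighborhood of the identity contains a ball on which $Df=A_1$ and a ball on which $Df=A_2$.
\end{theorem}

\noindent
Theorem \ref{flexthm} is proved in \S\ref{flexsect}. Hypothesis (a) holds for $\bH_m\times\bH_m$, for the nonabelian free Carnot groups, and for the nonabelian nilradicals with $\fg$ split and $I$ transitive (\S\ref{exsect}). These results yield exact thresholds.

\begin{corollary}\label{sharpcor} Let $p\ge1$.
\begin{itemize}
\item[(a)] All nondegenerate $W^{1,p}$ maps of $\bH_m\times\bH_m$, $m\ge1$, are locally products if and only if $p\ge2$.
\item[(b)] All nondegenerate $W^{1,p}$ maps of $\bH^\bC_m$, $m\ge2$, are holomorphic or antiholomorphic if and only if $p\ge2$.
\item[(c)] Let $\fg$ be split and $N$ rigid. All nondegenerate $W^{1,1}$ maps of $N$ are smooth if and only if $I$ is not transitive.
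\item[(d)] Let $N$ be the rigid group of real block unitriangular matrices with block sizes $(k,m,k)$, where $k,m\ge2$. All nondegenerate $W^{1,p}$ maps of $N$ are smooth if and only if $p\ge2$.
\end{itemize}
\end{corollary}

\noindent
The only assertion here that needs a further argument is the positive half of (d). It is given in \S\ref{twostepsect}.

\subsection{Reduction to Lie algebra cohomology}

Landsberg and Robles \cite{LR} proved rigidity theorems for homogeneous projective varieties in two steps. They first replaced a Pfaffian system by a weaker, filtered one. They then showed that its first nontrivial homogeneous component is a Lie algebra cohomology differential, so that Kostant's theorem applies. Our setting is also filtered, because the Pansu differential records only the leading term of $f$ with respect to the filtration. Lie algebra cohomology enters twice, the second time through Kostant's theorem, as in \cite{LR}.

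For Theorems \ref{prodthm} and \ref{cxthm} we pull back a $1$-form $\w$. The first nontrivial homogeneous component of $d(f^*\w)$ takes values in $H^2(\fn)$. Its degree $w$ may exceed $p$, so it cannot be computed by a pullback theorem. It still exists as a distribution, and a degree two identity shows that it is constant in certain directions. This regularity allows us to evaluate it by blowing up.

For Theorem \ref{flagthm} we pull back the vector fields in $\fg$ and keep only the component of highest degree, which involves nothing but $f$ and $Df$. We show that it satisfies linear equations along two foliations. The full system satisfied by $\fg$ is generated by $H_1(\fn,\fg^*)$. By Kostant's theorem:

\begin{quote}
{\it Each generator of the system involves a single simple root, and is therefore an equation along the leaves of one of the two foliations.}
\end{quote}

\noindent The conclusion is extrinsic, as in \cite{LR}: the map $f$ is induced by a linear transformation of $\fg$.

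\subsection{Overview}
The facts that we need about Sobolev maps are collected in \S\ref{sobsect}. The operators attached to $H^2(\fn)$ are constructed and applied in \S\ref{h2sect}. Flag manifolds are treated in \S\ref{flagsect} and the counterexamples in \S\ref{flexsect}. Two remaining rigidity statements are proved in \S\ref{restsect}.

\subsection{Generalizations}
We settle (Q1) for products, and for $\bH^\bC_m$ with $m\ge2$. For $\bH_1^\bC$ we show only that the threshold lies between $2$ and $12/5$. We answer (Q2) exactly for the groups of Corollary \ref{sharpcor}(d), and for the groups of Theorem \ref{flagthm} with $\fg$ split, but not for all rigid groups. For the free Carnot groups we obtain only the lower bound $2$. Our counterexamples are not constructed to be homeomorphisms, and the version of (Q2) for homeomorphisms is not addressed when $I$ is transitive.

\subsection{Notational conventions}
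Elements of $\fn$ are regarded as left-invariant vector fields. We write $d$ for the Carnot--Carath\'eodory distance, $\delta_r$ for the dilations and $|E|$ for Haar measure. For a graded homomorphism $A$, $|A|$ is its norm on the first layer. A {\it $v$-line} is a curve $\tau\mapsto xe^{\tau v}$ with $v\in\fn_1$. The letter $C$ denotes constants that may change from line to line.

\subsection{Acknowledgments}
Besides the use of Kostant's theorem, as in \cite{LR}, several known ideas enter the proofs. The use of differential forms to exclude oscillation of $Df$ comes from \cite{KMX1}. The operators of \S\ref{opsect} are components of Rumin's differential \cite{Rumin}. The blow-up in \S\ref{cxsect} is in the spirit of M\"uller's identification of the distributional determinant \cite{Mu}. Transporting vector fields by a contact map is the method of \cite{CDKR,OW,Lelmi,Austin}. Foliation preserving maps of Iwasawa groups are studied in \cite{CDKR,McC}. Lemma \ref{bddlem} is a Steinhaus argument. Lemmas \ref{graphlem} and \ref{gluelem} combine projection to a skeleton \cite{Haj} with Luckhaus's interpolation \cite{Luck}, and the iteration that follows is of convex integration type, as in \cite{KMSX1}.

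\section{Sobolev maps}\label{sobsect}

A measurable map $f:U\to N'$ is in $W^{1,p}_\loc$ if, for all $1$-Lipschitz functions $\chi$ on $N'$, the functions $\chi\circ f$ are in $L^p_\loc$ and their distributional horizontal gradients are bounded by a single function in $L^p_\loc$. The following facts hold for every $p\ge1$. See \cite{KMX2} and its appendices, and \cite{HKST}.

\begin{itemize}
\item[(S1)] On almost every $v$-line, $f$ agrees almost everywhere with an absolutely continuous horizontal curve of velocity $Df\,v$. The restriction of $f$ to almost every coset of a subgroup generated by horizontal vectors is in $W^{1,p}_\loc$. For two Sobolev maps, $Df=D\tilde f$ almost everywhere on $\{f=\tilde f\}$.
\item[(S2)] Put $f_{x,r}(z)=\delta_{1/r}\big(f(x)^{-1}f(x\,\delta_rz)\big)$. For almost every $x$, as $r\to0$, the maps $f_{x,r}$ converge in $L^p_\loc$ to the homomorphism $Df(x)$. Their horizontal derivatives also converge in $L^p_\loc$.
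\item[(S3)] The Poincar\'e inequality holds for $f$. If $p<\nu$, so does the Sobolev--Poincar\'e inequality with exponent $p^*=\nu p/(\nu-p)$.
\end{itemize}

If $\w$ is a $1$-form on $N'$, then $f^*\w$ denotes the horizontal form $v\mapsto\w(Df\,v)$, $v\in\fn_1$.

Let $\pi$ be the projection onto $\fn_s$. For $X\in\fn$ put
\begin{equation}\label{ydef}
y_X(x)=\pi(\Ad_{x^{-1}}X).
\end{equation}
This is the top component of the right-invariant vector field $X$. The next lemma says that $f$ may be differentiated along this field in the top degree.

\begin{lemma}\label{toplem}
Let $f\in W^{1,1}_\loc(U,N)$ and $X\in\fn$. As $t\to0^+$,
$$\delta_{t^{-1/s}}\big(f(x)^{-1}f(e^{tX}x)\big)\longrightarrow\exp\big(Df(x)\,y_X(x)\big)$$
locally in measure.
\end{lemma}

\begin{proof}
Put $r=t^{1/s}$, $x_t=e^{tX}x$ and $k_t=\delta_{1/r}(x^{-1}x_t)$. Since $x^{-1}x_t=\exp(t\Ad_{x^{-1}}X)$, we have $k_t\to k=\exp y_X(x)$. For all $z$,
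$$\delta_{1/r}\big(f(x)^{-1}f(x_t)\big)=f_{x,r}(k_tz)\,f_{x_t,r}(z)^{-1}.$$
Translations preserve measure, and $Df(x_t)\to Df(x)$ locally in measure. By (S2) the right side therefore converges locally in measure, as a function of $(x,z)$, to $A(kz)A(z)^{-1}=A(k)$, where $A=Df(x)$.
\end{proof}

\section{The first nontrivial degree of $H^2(\fn)$}\label{h2sect}

\subsection{The operators $\cD_R$}\label{opsect}
Let $X_1,\dots,X_n$ be a basis of $\fn_1$, with $n\ge2$. Then $\fn$ is a proper quotient of the free Lie algebra on the $X_i$. Let $w$ be the lowest degree of a nonzero relation. By Hopf's formula, $w$ is the lowest degree in which $H^2(\fn)\ne0$, and $H^2_w(\fn)$ is dual to the space of relations of degree $w$. The pairing $\langle\Omega,R\rangle$ is obtained by evaluating the relation $R$ in the central extension defined by the cocycle $\Omega$.

Expand $R$ in the tensor algebra as $R=\sum D_iX_i$. Regard the $D_i$ as left-invariant differential operators, homogeneous of order $w-1$. For a horizontal $1$-form $\eta$ with coefficients in $L^1_\loc$, define the distribution
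$$\cD_R\,\eta=\sum_i D_i\big(\eta(X_i)\big).$$

\begin{lemma}\label{hopflem}
We have $\sum D_iX_i=0$ as an operator on $N$. If $\w$ is a smooth $1$-form such that $d\w$ is left-invariant of degree $w$, then $\cD_R\,\w$ is the constant $\langle d\w,R\rangle$.
\end{lemma}

\begin{proof}
The first statement holds because $R$ is a relation of $\fn$. On $N\times\bR$ put $\tilde X=X+\w(X)\partial_t$. Then $[\tilde X,\tilde Y]=\widetilde{[X,Y]}+d\w(X,Y)\partial_t$, so these fields and $\partial_t$ span the central extension defined by $d\w$. Hence $R(\tilde X_1,\dots,\tilde X_n)=\langle d\w,R\rangle\partial_t$. Apply both sides to the function $t$.
\end{proof}

\noindent The lemma and its proof also apply to complex Carnot groups, with holomorphic fields and forms.

We will use the following identity. If $X,Y\in\fn_1$ commute and $u,u'\in W^{1,2}_\loc$, then
\begin{equation}\label{jac}
Y(u\,Xu')-X(u\,Yu')=Yu\,Xu'-Xu\,Yu'
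\end{equation}
as distributions. It is clear for smooth functions, and both sides are continuous on $W^{1,2}_\loc$.

\subsection{Products}

\begin{lemma}\label{seplem}
Let $N^1,N^2,N'$ be Carnot groups, with $\dim N^1\ge2$. Let $U_i\subset N^i$ be open and connected, and let $g\in W^{1,2}_\loc(U_1\times U_2,N')$. Assume that at almost every point one of the following holds:
\begin{itemize}
\item[(i)] $Dg$ is injective on $\fn^1$ and zero on $\fn^2$;
\item[(ii)] $Dg$ is zero on $\fn^1$.
\end{itemize}
Then, up to a null set, the set where \emph{(i)} holds has the form $E\times U_2$.
\end{lemma}

\begin{proof}
Fix a nonzero relation $R$ of $\fn^1$ of the lowest degree $w$. Let $\w$ be a smooth compactly supported $1$-form on $N'$. It is a finite sum of forms $\phi\,d\chi$ with $\phi,\chi\in C_c^\infty$. Let $X\in\fn^1_1$ and $Y\in\fn^2_1$. At almost every point $Dg\,X=0$ or $Dg\,Y=0$. Applying \eqref{jac} to $\phi\circ g$ and $\chi\circ g$ gives $Y(g^*\w(X))=X(g^*\w(Y))$. Since $Y$ commutes with the $D_i$, Lemma \ref{hopflem} gives
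$$Y\,\cD_R\,g^*\w=\sum D_iX_i\big(g^*\w(Y)\big)=0 .$$
Write $g_y=g(\cdot,y)$. Using countable dense families of forms and test functions, we obtain a set $U_2'\subset U_2$ of full measure such that
\begin{equation}\label{indep}
\cD_R\,g_y^*\w=\cD_R\,g_{y'}^*\w\qquad\text{for all $y,y'\in U_2'$ and all $\w$.}
\end{equation}

If the lemma fails, there are $y,y'\in U_2'$ and $x\in U_1$ such that (S2) holds at $x$ for both $g_y$ and $g_{y'}$, the map $A=Dg_y(x)$ is injective, and $Dg_{y'}(x)=0$. By Lemma \ref{hopflem} there is a smooth form $\w_0$ on $N^1$ with $\cD_R\,\w_0=1$. Choose $\phi\in C_c^\infty(N^1)$ with $\int\phi=1$. As $A$ is an embedding, there is a compactly supported $\w$ with $A^*\w=\w_0$ near the support of $\phi$.

Let $\w_r$ be the pullback of $\w$ by $z\mapsto\delta_{1/r}(g_y(x)^{-1}z)$, and put $\phi_r(x')=\phi(\delta_{1/r}(x^{-1}x'))$. Let $\nu_1$ be the homogeneous dimension of $N^1$. By homogeneity and (S2),
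$$r^{w-\nu_1}\big\langle\cD_R\,g_y^*\w_r,\phi_r\big\rangle=\big\langle\cD_R\,(g_y)_{x,r}^*\,\w,\phi\big\rangle\longrightarrow\big\langle\cD_R\,A^*\w,\phi\big\rangle=1 .$$
On horizontal unit vectors $|\w_r|\le C/r$. The horizontal derivatives of $\phi_r$ of order $w-1$ are bounded by $Cr^{1-w}$. Hence
$$r^{w-\nu_1}\big|\big\langle\cD_R\,g_{y'}^*\w_r,\phi_r\big\rangle\big|\le Cr^{-\nu_1}\int_{B(x,Cr)}|Dg_{y'}|\longrightarrow0 .$$
This contradicts \eqref{indep}.
\end{proof}

\noindent{\it Proof of Theorem \ref{prodthm}.}
A graded isomorphism $\fn\to\fn'$ maps each factor isomorphically onto a factor. (This is \cite[Theorem 1.1]{KMX1} applied to the isomorphism itself.) Let $E_{aj}$ be the set where $Df$ maps $\fn^a$ onto $\fn'^j$. Apply Lemma \ref{seplem} to the $j$-th component $f^j$ of $f$, with $N^1=N^a$ and $N^2$ the product of the other factors. It shows that membership in $E_{aj}$ depends only on the coordinate $x_a$.

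For $a\ne b$ the sets $E_{aj}$ and $E_{bj}$ are disjoint and depend on independent variables, so one of them is null. Thus for each $j$ a single $E_{aj}$ has full measure. The derivatives of $f^j$ along the other factors then vanish, so $f^j$ depends only on $x_a$. \hfill\qed

\subsection{Complex groups}\label{cxsect}\ \smallskip

\noindent{\it Proof of Theorem \ref{cxthm}.}
We may assume $p<\nu$. The hypothesis on $p$ says that
\begin{equation}\label{holder}
\frac{w-1}{p^*}+\frac1p<1 .
\end{equation}
Since $\nu\ge8$, it also implies that $p>2$ when $w\ge3$. Write $\fn\ot_\bR\bC=\fn^{1,0}\op\fn^{0,1}$, a sum of commuting ideals. Let $R$ be a relation of $\fn^{1,0}$ of degree $w$, and let $\Omega$ be a cocycle of degree $w$. Let $\w$ be a holomorphic polynomial $1$-form, homogeneous of degree $w$, with $d\w=\Omega$. Its horizontal coefficients have degree $w-1$. By \eqref{holder} and (S3), $\eta=f^*\w$ is locally integrable.

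A horizontal complex line is an abelian subgroup $\bR^2$. On almost every coset of it, $f$ is in $W^{1,p}_\loc$ and $d\eta=f^*\Omega$. For $w=2$ this is \eqref{jac}, because $\w$ is then a combination of forms $z_a\,dz_b$ in the first layer coordinates. For $w\ge3$ it follows from \eqref{jac} because $p>2$, so that $f$ is continuous on the coset. Now $Df$ maps complex lines to complex lines, and $\Omega$ vanishes on these. So $\eta$ is closed on almost every coset. By Fubini's theorem, $X\eta(\bar X)=\bar X\eta(X)$ for all $X\in\fn_1^{1,0}$. Polarizing,
$$X\eta(\bar Y)=\bar Y\eta(X)\qquad\text{for all }X,Y\in\fn_1^{1,0}.$$
Hence $\bar Y\cD_R\,\eta=\sum D_iX_i\,\eta(\bar Y)=0$. The distribution $\Theta=\cD_R\,\eta$ is thus annihilated by $\fn^{0,1}$, so it is a holomorphic function.

We evaluate $\Theta$ at a point $x$ where (S2) holds. A left translate of $\w$ differs from $\w$ by $d\phi$, with $\phi$ a holomorphic polynomial of degree at most $w$. By \eqref{holder} and (S1), $f^*d\phi$ is the horizontal differential of the locally integrable function $\phi\circ f$. It is therefore annihilated by $\cD_R$. By homogeneity,
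$$\Theta(x\,\delta_rz)=\big(\cD_R\,f_{x,r}^*\w\big)(z).$$
By (S3) the maps $f_{x,r}$ are bounded in $L^{p^*}_\loc$. By \eqref{holder} the forms $f_{x,r}^*\w$ are then bounded in $L^q_\loc$ for some $q>1$. They converge in measure to $A^*\w$, where $A=Df(x)$, and hence they converge in $L^1_\loc$. Thus $\Theta(x)=\cD_R\,A^*\w$. This equals $\langle A^*\Omega,R\rangle$ if $A$ is linear, and $0$ if $A$ is antilinear.

Suppose that $Df$ is linear on a set of positive measure. A linear automorphism acts invertibly on $H^2_w(\fn)$. Letting $\Omega$ and $R$ run through bases, we find a pair for which $\Theta\not\equiv0$. Then $\Theta\neq0$ almost everywhere, so $Df$ is linear almost everywhere. The first layer coordinates of $f$ are therefore holomorphic. Hence $Df$ is locally bounded, and all holomorphic coordinates of $f$ are annihilated by $\fn_1^{0,1}$. So $f$ is holomorphic. In the remaining case $Df$ is antilinear almost everywhere, and the same reasoning shows that $f$ is antiholomorphic. \hfill\qed

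\section{Flag manifolds}\label{flagsect}

\subsection{The root gradings}\label{gradsect}
Let $\ft\subset\fg$ be a maximal $\bR$-diagonalizable subalgebra, with simple restricted roots $\alpha_i$. The set $I$ defines a grading $\fg=\fg_{-s}\op\cdots\op\fg_s$, the degree of a root being the sum of its coefficients on $I$. Put $\fn=\fg_{>0}$ and $\fp=\fg_{\le0}$. The flag manifold $\cF$ is the conjugacy class of $\fp$, and $x\mapsto\Ad_x\fp$ identifies $N$ with an open cell of $\cF$. The normalizer of $\fg_{<s}$ is $\fp$. So $\cF$ is embedded in a Grassmannian of subspaces of $\fg$, with $x\in N$ corresponding to $\Ad_x\fg_{<s}$.

We use Yamaguchi's theorem \cite[\S5]{Yam}, itself a consequence of Kostant's. The group $N$ is rigid unless it is abelian, or a real or complex Heisenberg group, or the nilradical of type $(A_l,\{\alpha_1,\alpha_i\})$ or $(C_l,\{\alpha_1,\alpha_l\})$ in a split or complex algebra. When $N$ is rigid, the smooth contact vector fields on any connected open subset are exactly the elements of $\fg$.

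Assume that $N$ is rigid. A smooth contact diffeomorphism between connected open sets then acts on $\fg$ by an automorphism. It matches the isotropy algebras of corresponding points, so it is induced by that automorphism.

For $O\subset I$, let $V^O\subset\fn_1$ be the sum of the degree one root spaces whose nonzero coefficient on $I$ lies in $O$. An element of $\Aut(\fn)$ is induced by an automorphism of $\fg$ that preserves the grading. After composing with an inner automorphism generated by $\fg_0$, we may assume that it preserves $\ft$ and the positive roots. Hence $\Aut(\fn)$ permutes the spaces $V^{\{i\}}$ through diagram automorphisms that preserve $I$. If $I$ is not transitive and $O$ is an orbit, then $\Aut(\fn)$ preserves $V^O$ and $V^{I\setminus O}$. So the first assertion of Theorem \ref{flagthm} follows from

\begin{proposition}\label{flagprop}
Let $N$ be rigid, and let $I=O\sqcup O'$ with $O,O'$ nonempty. Let $f\in W^{1,1}_\loc(U,N)$ be nondegenerate, and assume that $Df$ preserves $V^O$ and $V^{O'}$ almost everywhere. Then $f$ agrees almost everywhere with the transformation of $\cF$ induced by an automorphism of $\fg$.
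\end{proposition}

The proof occupies the rest of this section. Let $Z\in\ft$ be the grading element of $O'$. Thus $\alpha_i(Z)=1$ for $i\in O'$, and the other simple roots vanish on $Z$. It is central in $\fg_0$, and it acts on $\fn_s$ by a scalar $c>0$. Its centralizer $\fm$ in $\fn$ is the subalgebra generated by $V^O$. The corresponding subgroup $M$ is the stabilizer of $Z$ in $N$. Define $Z'$, $\fm'$ and $M'$ by exchanging $O$ and $O'$.

Extend $\pi$ to the projection $\fg\to\fg_s=\fn_s$, and define $y_X$ by \eqref{ydef} for all $X\in\fg$. The {\it top component of the pullback of $X$} is the measurable function
\begin{equation}\label{Ydef}
Y_X(x)=Df(x)^{-1}\,y_X(f(x))\ \in\ \fn_s .
\end{equation}

\subsection{The system along the leaves}
We work locally, in a box for the foliation by the cosets $xM$. A {\it plaque} is a leaf of the foliation of the box.

\begin{lemma}\label{leaflem}
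Let $X\in\fg$. On almost every plaque $L$, the function $Y_X$ agrees almost everywhere with $y_{X'}$ for some $X'\in\fg$ depending on $L$. The same holds for the plaques of $M'$.
\end{lemma}

\begin{proof}
Put $F(x)=\Ad_{f(x)}Z$. By (S1), $F$ is constant on almost every $v$-line, for each $v\in V^O$. So every bounded continuous function of $F$ is annihilated by $V^O$, and hence by $\fm$. Therefore $F$ is essentially constant on almost every plaque. Equivalently, $f$ maps almost every plaque into a coset of $M$.

Let $\cL_0$ be the space of polynomial functions $y_X|_M$, $X\in\fg$. For a plaque $L$ as above, consider the following spaces of functions on $L$, modulo null sets:
$$\cL=\{y_X|_L:X\in\fg\},\qquad\cL'=\{y_X\circ f|_L:X\in\fg\}.$$
We have $y_X(xb)=y_{X''}(b)$ with $X''=\Ad_{x^{-1}}X$. Hence $\dim\cL=\dim\cL_0$. Likewise $\cL'$ is a pullback of $\cL_0$, since $f(L)$ lies in a coset of $M$. So
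\begin{equation}\label{dims}
\dim\cL'\le\dim\cL .
\end{equation}
For $b\in M$, the vector $y_{X''}(b)$ depends only on the component of $X''$ in the $c$-eigenspace of $Z$, and this eigenspace lies in $\fn$. So $\cL$ consists of the functions $y_X|_L$ with $X\in\fn$.

Let $X\in\fn$ and put $h_t(x)=f(x)^{-1}f(e^{tX}x)$. The polynomial $h\mapsto\pi(\Ad_hZ)$ on $N$ is homogeneous of degree $s$. At $h=e^W$ with $W\in\fn_s$, it equals $-cW$. By Lemma \ref{toplem},
$$t^{-1}\,\pi\big(\Ad_{f(x)^{-1}}F(e^{tX}x)\big)=t^{-1}\,\pi(\Ad_{h_t(x)}Z)\longrightarrow-c\,Df(x)\,y_X(x)$$
locally in measure, and so almost everywhere along a sequence $t\to0$. Left translations preserve the foliation. Hence $F(e^{tX}x)$ is constant on almost every plaque, and the left side restricts to an element of $\cL'$. A finite dimensional space is closed under convergence almost everywhere. Thus, for almost every $L$, multiplication by $Df$ maps $\cL$ into $\cL'$. This map is injective, so by \eqref{dims} it is onto. Therefore $Y_X|_L\in\cL$ for every $X\in\fg$.
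\end{proof}

\begin{lemma}\label{bddlem}
The functions $Y_X$ are locally bounded.
\end{lemma}

\begin{proof}
Let $Y=Y_X$ and $v\in V^O\cup V^{O'}$. By Lemma \ref{leaflem}, $Y$ is locally a polynomial of degree at most $s$ on almost every $v$-line. So there are constants $c_l$ such that, for each small $\tau$ and almost every $x$ near a given point,
$$Y(x)=\sum_{l=1}^{s+1}c_l\,Y(xe^{l\tau v}).$$
By Chow's theorem there are $v_1,\dots,v_k\in V^O\cup V^{O'}$ such that the polynomial map $\gamma(\tau)=e^{\tau_1v_1}\cdots e^{\tau_kv_k}$ is a submersion at some point, and hence almost everywhere. Iterating the formula, we find that for almost every $x$ and almost every $\tau$ in a small cube,
$$Y(x)=\sum_{l_1,\dots,l_k}c_{l_1}\cdots c_{l_k}\,Y\big(x\,\gamma(l_1\tau_1,\dots,l_k\tau_k)\big).$$
Each of the finitely many maps $\tau\mapsto\gamma(l_1\tau_1,\dots,l_k\tau_k)$ pushes Lebesgue measure on the cube forward to an absolutely continuous measure. The measure of $\{|Y|>\Lambda\}$ in a fixed neighborhood tends to $0$ as $\Lambda\to\infty$. So for large $\Lambda$, uniformly in $x$, all the points on the right avoid this set for a set of $\tau$ of positive measure. Hence $|Y(x)|\le C\Lambda$.
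\end{proof}

\subsection{Applying Kostant's theorem}
Regard $U(\fn)\ot\fn_s^*$ as the space of left-invariant differential operators from $\fn_s$-valued functions to scalar functions. The coadjoint action gives a map of graded $\fn$-modules
$$U(\fn)\ot\fn_s^*\longrightarrow\fg^*,$$
which sends an operator $K$ to the functional $X\mapsto(Ky_X)(e)$. The $\fn$-invariants of $\fg$ are $\fn_s$. So this map induces an isomorphism on $H_0(\fn,\cdot)$, and in particular it is onto. Its kernel $\cK$ then satisfies $\cK/\fn\cK\cong H_1(\fn,\fg^*)$. By left invariance, $\cK$ annihilates every $y_X$.

Kostant's theorem \cite{Kostant} describes $H_1(\fn_\bC,V)$ for an irreducible $\fg_\bC$-module $V$ of lowest weight $\lambda$. It is a sum of irreducible $(\fg_0)_\bC$-modules, one for each simple root $\alpha$ of $\fg_\bC$ occurring in $\fn_\bC$. The summand for $\alpha$ has lowest weight $\lambda+(1-\langle\lambda,\alpha^\vee\rangle)\alpha$.

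\begin{lemma}\label{kostlem}
The $U(\fn)$-module $\cK$ is generated by its intersections with $U(\fm)\ot\fn_s^*$ and $U(\fm')\ot\fn_s^*$.
\end{lemma}

\begin{proof}
Apply Kostant's theorem to the irreducible summands of $\fg_\bC^*$. Each root $\alpha$ that occurs restricts to some $\alpha_i$ with $i\in I$. If $i\in O$, then $\alpha(Z)=0$. So $Z$ acts on the corresponding summand of $H_1$ with eigenvalue $-c$, as it does on $\fn_s^*$. The $(-c)$-eigenspace of $Z$ in $U(\fn)\ot\fn_s^*$ is $U(\fm)\ot\fn_s^*$. If $i\in O'$, the same argument applies to $Z'$ and $\fm'$.
\end{proof}

\noindent{\it Proof of Proposition \ref{flagprop}.}
By Lemma \ref{bddlem}, $Y_X$ is a distribution. An operator in $\cK\cap(U(\fm)\ot\fn_s^*)$ differentiates only along the plaques of $M$. By Lemma \ref{leaflem} and Fubini's theorem it annihilates $Y_X$. The same holds for $\fm'$. By Lemma \ref{kostlem}, $\cK\,Y_X=0$.

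Since $\fg^*$ is finite dimensional, $\cK$ contains all homogeneous operators of large degree. So $Y_X$ is a polynomial on the connected set $U$. The functional $K\mapsto(KY_X)(e)$ defined by this polynomial vanishes on $\cK$, so it is given by a unique element $\Phi X\in\fg$. Then $Y_X=y_{\Phi X}$. In view of \eqref{Ydef}, the linear map $\Phi:\fg\to\fg$ satisfies
\begin{equation}\label{phi}
\pi(\Ad_{f(x)^{-1}}X)=Df(x)\,\pi(\Ad_{x^{-1}}\Phi X)\qquad\text{for all $X$ and almost every $x$.}
\end{equation}

We claim that $\Phi$ is invertible. If $\Phi X=0$, then $y_X\circ f=0$ almost everywhere. Blow up at a point $x$ where (S2) holds and $Df(x)$ is invertible. This shows that the polynomial $y_X$ can have no lowest nonzero homogeneous term at $f(x)$. So $y_X=0$, and $X=0$.

Taking kernels in \eqref{phi} gives
$$\Ad_{f(x)}\fg_{<s}=\Phi^{-1}\big(\Ad_x\fg_{<s}\big).$$
Thus $f$ agrees almost everywhere with a real analytic immersion $\sigma$ of $U$ into the Grassmannian. By continuity $\sigma$ takes values in $\cF$. Near a point where it takes values in $N$, it is a smooth contact diffeomorphism. There it is induced by an automorphism of $\fg$, by \S\ref{gradsect}. By analyticity this holds on all of $U$. \hfill\qed

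\section{Flexibility for $p<2$}\label{flexsect}

Fix $p$ with $1<p<2$. The case $p=1$ of Theorem \ref{flexthm} follows from this one.

\subsection{Maps that factor through graphs}
Fix a basis $\cV$ of $\fn_1$. Any two points $z,z'\in N$ are joined by a path of length at most $Cd(z,z')$ made of finitely many segments of $v$-lines with $v\in\cV$ \cite[Lemma 1.40]{FS}. Let $\cR\subset\End(\fn)$ be the set of maps $\xi\ot v$, with $\xi\in\fn_1^*$ and $v\in\cV$, extended by zero on the higher layers.

Let $\Omega\subset N$ be bounded and open, and let $\eta>0$. Take a Whitney cover of $\Omega$ by balls $B_i=B(x_i,r_i)$, where $r_i$ is a small fixed multiple of $\min(\eta,\dist(x_i,N\setminus\Omega))$. Then intersecting balls have comparable radii. A fixed large multiple $B_i^*$ of $B_i$ lies in $\Omega$, and the $B_i^*$ have bounded overlap. Take a subordinate partition of unity $\phi_i$ with Lipschitz constants at most $C/r_i$.

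\begin{lemma}\label{graphlem}
Let $z_i\in N$, and put $o_i=\max\{d(z_i,z_j):B_j\cap B_i\ne\emptyset\}$. There is a map $g\in W^{1,p}_\loc(\Omega,N)$ such that $Dg\in\cR$ almost everywhere, $d(g,z_i)\le Co_i$ on $B_i$, and
$$\int_\Omega|Dg|^p\le C\sum_i|B_i|\,(o_i/r_i)^p .$$
\end{lemma}

\begin{proof}
Let $\Gamma$ be the graph with a vertex for each $i$ and an edge for each pair of intersecting balls. Map $\Gamma$ to $N$ by sending $i$ to $z_i$, and each edge at constant speed to a path as above.

Choose independent random numbers $t_i$, uniform in $[1,2]$, and put $\psi_i=t_i\phi_i$. Let $a(x)$ be the largest of the numbers $\psi_i(x)$ and $b(x)$ the third largest, counting zeros. Off the closed set $\Sigma=\{a=b\}$, put
$$\lambda_i=\frac{(\psi_i-b)_+}{\sum_j(\psi_j-b)_+}\,.$$
At most two of the $\lambda_i(x)$ are nonzero, so they are the barycentric coordinates of a point of $\Gamma$. Let $g(x)$ be its image in $N$. Then $g$ is locally Lipschitz off $\Sigma$ and $Dg\in\cR$. On $B_i$ we have $d(g,z_i)\le Co_i$ and
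$$|Dg|\le\frac{C}{r_i\,(a-b)}\max\{o_j:B_j\cap B_i\neq\emptyset\}.$$

Bounded overlap gives $a\ge1/C$. If $a(x)-b(x)<\e$ with $\e$ small, then three of the independent variables $t_i\phi_i(x)$ are bounded below and lie within $\e$ of each other. This has probability at most $C\e^2$. Since $p<2$, the expectation of $(a(x)-b(x))^{-p}$ is bounded uniformly in $x$. So the asserted estimate holds in expectation.

Finally, a fixed line meets $\Sigma$ only if, for some $i,j,k$, the point $(t_j/t_i,\,t_k/t_i)$ lies on the locally Lipschitz plane curve traced by $(\phi_i/\phi_j,\,\phi_i/\phi_k)$ along that line. This has probability zero. So, almost surely, almost every $v$-line with $v\in\cV$ avoids $\Sigma$. Then $g$ is absolutely continuous on these lines, and hence is a Sobolev map. A suitable choice of the $t_i$ completes the proof.
\end{proof}

\begin{lemma}\label{gluelem}
Let $u,f\in W^{1,p}(B,N)$, and let $\Omega=\{\rho-\eta<d(x,e)<\rho\}$, where $0<\eta<\rho<1$. There is a map $g\in W^{1,p}(B,N)$, equal to $u$ inside the annulus $\Omega$ and to $f$ outside it, with
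$$\int_\Omega|Dg|^p\le C\int_\Omega\big(|Du|^p+|Df|^p+\eta^{-p}d(u,f)^p\big).$$
\end{lemma}

\begin{proof}
Put $u_i=u$ if $d(x_i,e)<\rho-\eta/2$, and $u_i=f$ otherwise. By the Poincar\'e inequality there are points $z_i$ with
$$\int_{B_i}d(u_i,z_i)^p\le Cr_i^p\int_{B_i^*}|Du_i|^p .$$
Two intersecting balls of different types have radii comparable to $\eta$. A second application of the Poincar\'e inequality, on a ball containing the neighbors of $B_i$, therefore gives
$$|B_i|\,(o_i/r_i)^p\le C\int_{B_i^*}\big(|Du|^p+|Df|^p+\eta^{-p}d(u,f)^p\big).$$
Define $g$ on $\Omega$ by Lemma \ref{graphlem}. The estimate follows by summing over $i$.

The same inequalities show that $d(g,f)/\dist(\cdot,N\setminus\Omega)$ is in $L^p$ near the outer sphere. Let $\chi$ be $1$-Lipschitz. Multiplying $\chi\circ g-\chi\circ f$ by the cutoffs $\min(1,k\,\dist(\cdot,N\setminus\Omega))$ and letting $k\to\infty$, we see that its extension by zero is in $W^{1,p}$ near the outer sphere. The inner sphere is treated in the same way, with $u$ in place of $f$.
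\end{proof}

\subsection{Changing the differential}
For Borel sets $\cA,\cB\subset\End(\fn)$, write $\cA\prec\cB$ if there is a constant $C$ with the following property. Every $A\in\cA$ is the limit in $L^p(B)$ of maps $u_k\in W^{1,p}(B,N)$ with $Du_k\in\cB$ almost everywhere and $\limsup\int_B|Du_k|^p\le C|A|^p$.

\begin{lemma}\label{chainlem}
Under the hypotheses of Theorem \ref{flexthm}, and for a suitable basis $\cV$,
$$\End(\fn)\prec\cR\prec\overline{\Aut}(\fn)\prec\Aut(\fn).$$
\end{lemma}

\begin{proof}
For the first relation apply Lemma \ref{graphlem} on $2B$, with $z_i=A(x_i)$ and $\eta\to0$. Here $o_i\le C|A|r_i$. For the last, take the $u_k$ to be automorphisms converging to $A$. It remains to approximate $\xi\ot v$. Below we regard elements of $\fn_1^*$ as functions on $N$.

In case (a), let $\xi_0\ot v_0\in\overline{\Aut}(\fn)$ be nonzero. The set $\overline{\Aut}(\fn)$ is stable under left and right multiplication by $\Aut(\fn)$, which contains $\delta_r$ for all real $r\neq0$. By irreducibility, the orbits of $v_0$ and $\xi_0$ contain bases $\cV$ and $\Xi$. Expand $\xi=\sum_{a=1}^n\xi_a$, where the $\xi_a$ are multiples of the elements of $\Xi$. Then $n\xi_a\ot v\in\overline{\Aut}(\fn)$. Let $z$ run through a finite $1/k$-net of $B$, and put
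$$\phi_k(x)=\max_z\Big(\xi(z)+\min_an\big(\xi_a(x)-\xi_a(z)\big)\Big).$$
A minimum is at most an average, so $\xi-C|\xi|/k\le\phi_k\le\xi$ on $B$. Almost everywhere $d\phi_k$ is one of the $n\xi_a$. Take $u_k=\exp(\phi_kv)$.

In case (b), any basis $\cV$ will do. The conformally symplectic maps $\mathrm{diag}(1,\e,\dots,\e,\e^2)$ converge to a map of complex rank one. The symplectic group is transitive on nonzero vectors and on nonzero covectors. So $\overline{\Aut}(\fn)$ contains $\ell\ot v$ and $\bar\ell\ot v$ for every $\bC$-linear functional $\ell$ on $\fn_1$. Write $\xi=\mathrm{Re}\,\ell$. Let $\sigma_k$ be a sawtooth function with slopes $\pm1$ and amplitude $1/k$. Take $u_k=\exp\big((\mathrm{Re}\,\ell+i\,\sigma_k(\mathrm{Im}\,\ell))\,v\big)$.
\end{proof}

\begin{lemma}\label{replem}
Assume $\cA\prec\cB$. Let $\Omega$ be bounded and open, $f\in W^{1,p}(\Omega,N)$, and $\e>0$. Let $E\subset\{Df\in\cA\}$ be measurable. Then there are $\tilde f\in W^{1,p}(\Omega,N)$ and $S\subset\Omega$ such that
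\begin{itemize}
\item[(i)] $\tilde f=f$ off $E\cup S$, and also off a compact subset of $\Omega$;
\item[(ii)] $D\tilde f\in\cB$ almost everywhere on $E\setminus S$;
\item[(iii)] $\int_S(1+|D\tilde f|^p)<\e$ and $\int_E|D\tilde f|^p\le C\int_E|Df|^p+\e$.
\end{itemize}
The constant $C$ is independent of $f$, $E$ and $\e$.
\end{lemma}

\begin{proof}
Fix a small $\kappa>0$. Let $x\in E$ be a density point of $E$ at which (S2) holds, and put $A=Df(x)$. Choose $\lceil1/\kappa\rceil$ disjoint annuli of a common width $\eta$ in $\{1-\kappa<d(\cdot,e)<1-\kappa/2\}$. Choose $u$ with $Du\in\cB$ almost everywhere and
$$\int_B|Du|^p\le C|A|^p+\kappa,\qquad\eta^{-p}\int_Bd(u,A)^p<\kappa .$$
On one of the annuli, the integral of $|Du|^p$ is at most $C\kappa(1+|A|^p)$. Glue $u$ to $f_{x,r}$ across this annulus by Lemma \ref{gluelem}, and call the result $g$.

Let $S_x\subset B$ consist of the annulus, the part of $B$ outside it, and the points $z$ with $x\,\delta_rz\notin E$. For all small $r$ we have
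\begin{equation}\label{local}
\int_{S_x}(1+|Dg|^p)\le C\kappa\,(1+|A|^p).
\end{equation}
Indeed, on the first two parts this follows from Lemma \ref{gluelem} and (S2). On the third it holds because its measure tends to $0$ with $r$, while $|Du|^p$ is a fixed integrable function. Undoing the rescaling, we obtain a modification of $f$ inside $B(x,r)$. For small $r$ we also have $|A|^p\,|B(x,r)|\le2\int_{E\cap B(x,r)}|Df|^p$.

By Vitali's theorem, finitely many disjoint balls of this kind cover $E$ up to a set $E'$ with $\int_{E'}(1+|Df|^p)<\kappa$. Make the modification in each of them. Let $S$ be the union of $E'$ and the rescaled sets $S_x$. Then (i) and (ii) hold. Summing \eqref{local} and the bounds on $\int_B|Du|^p$ gives (iii) when $\kappa$ is small.
\end{proof}

\noindent{\it Proof of Theorem \ref{flexthm}.}
By Lemma \ref{gluelem} there are maps in $W^{1,p}(B,N)$ that equal $A_1$, respectively $A_2$, on $\frac12B$ and equal $e$ outside $\frac34B$. Take disjoint balls $B_l\subset B$ that shrink to the identity. Place rescaled copies of the two maps alternately in them, and extend by $e$. This gives $f_0\in W^{1,p}(B,N)$. Let $\Omega$ be the complement in $B$ of the closure of $\bigcup\frac12B_l$. We will change $f_0$ only in $\Omega$.

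Apply Lemma \ref{replem} three times, along the chain of Lemma \ref{chainlem}, each time removing from $E$ the exceptional sets already produced. This shows that its conclusion holds with $\cA=\End(\fn)$ and $\cB=\Aut(\fn)$. Use this to pass from $f_{k-1}$ to $f_k$, with $\e=2^{-k}$ and $E=\{Df_{k-1}\notin\Aut(\fn)\}\cap\Omega$. We obtain sets $S_k$ such that, for $k\ge1$,
$$Df_k\in\Aut(\fn)\text{ off }S_k,\qquad f_{k+1}=f_k\text{ off }S_k\cup S_{k+1},\qquad\int_{S_k}(1+|Df_k|^p)<2^{-k}.$$
By (iii), $\int|Df_{k+1}|^p\le\int|Df_k|^p+C2^{-k}$. The sets $\Omega_k=\Omega\setminus\bigcup_{l\ge k}S_l$ exhaust $\Omega$ up to a null set. So the $f_k$ converge almost everywhere to a map $f$, with $f=f_k$ on $\Omega_k$.

Let $\chi$ be $1$-Lipschitz. The functions $\chi\circ f_k-\chi\circ f_0$ have compact support in $\Omega$ and are bounded in $W^{1,p}$. Since $p>1$, it follows that $\chi\circ f\in W^{1,p}(B)$. On $\Omega_k$ its gradient is that of $\chi\circ f_k$. So the gradient is bounded by $\lim|Df_k|$, which is in $L^p$ by Fatou's lemma. Hence $f\in W^{1,p}(B,N)$. By (S1), $Df=Df_k\in\Aut(\fn)$ almost everywhere on $\Omega_k$. On the balls $\frac12B_l$ we have $f=f_0$. \hfill\qed

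\subsection{Examples}\label{exsect}
We check hypothesis (a) in the cases listed in the introduction.

For $\bH_m\times\bH_m$, the symplectic groups and the exchange of the factors act irreducibly on $\fn_1$. The automorphisms $(\mathrm{diag}(1,\e,\dots,\e,\e^2),\delta_\e)$ converge to a map of rank one. For a free Carnot group, $\Aut(\fn)=GL(\fn_1)$.

Let $\fg$ be split and $I$ transitive. The spaces $V^{\{i\}}$ are irreducible, pairwise nonisomorphic $\fg_0$-modules. Diagram automorphisms lift to $\fg$ and permute them transitively, so $\Aut(\fn)$ acts irreducibly on $\fn_1$. Fix $i\in I$, and choose $T\in\ft$ with $\alpha_i(T)=0$ and all other simple roots negative on $T$. As $t\to\infty$, the automorphisms $\exp(t\,\mathrm{ad}\,T)$ converge on $\fn_1$ to the projection onto the line $\fg_{\alpha_i}$.

The negative assertions of Corollary \ref{sharpcor} now follow from Theorem \ref{flexthm}, with $A_1$ the identity. For $A_2$ take the exchange of the factors in (a), complex conjugation in (b), and $\delta_2$ in (c) and (d).

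\section{Remaining rigidity proofs}\label{restsect}

\subsection{Smoothness in Theorem \ref{flagthm}}\label{splitsect}
Let $\sigma$ be the transformation of $\cF$ that agrees with $f$ almost everywhere. We must show that $\sigma(U)\subset N$. If $f$ is continuous, then $f=\sigma$ on all of $U$, and we are done.

If $\fg$ is split, then $\cF\setminus N$ is the closure of the union of the Bruhat cells of real codimension one. So if $\sigma(U)\not\subset N$, then $U$ contains a piece of a smooth hypersurface that $\sigma$ maps outside $N$. Since $\fn_1$ generates $\fn$, some $v\in\fn_1$ is transverse to this hypersurface at some point. Then $f$ is unbounded on a family of compact segments of $v$-lines of positive measure. This contradicts (S1). \hfill\qed

\subsection{The block groups of Corollary \ref{sharpcor}(d)}\label{twostepsect}
Here $\fg=\mathfrak{sl}_{2k+m}\bR$ and $I=\{k,k+m\}$. The group $N$ is rigid by \S\ref{gradsect}, since $k\ge2$. We have $\fn_1=V\op V'$, with $V=\Hom(\bR^m,\bR^k)$ and $V'=\Hom(\bR^k,\bR^m)$. Both summands are abelian, and $[X,Y]=XY$ for $X\in V$ and $Y\in V'$. Each element of $\Aut(\fn)$ preserves or exchanges them. Let $f\in W^{1,2}_\loc$ be nondegenerate, and let $E$ be the set where $Df$ preserves them.

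Let $X\in V$ have rank one, and put $W=\{Y\in V':XY=0\}$. Then $\dim W=k(m-1)\ge2$, and $W\op\bR X$ is an abelian subalgebra. Let $g$ be the $V'$-component of the first layer coordinate of $f$. On $E$, the differential $Dg$ is injective on $W$ and zero on $X$. Off $E$ it is zero on $W$. Apply Lemma \ref{seplem} locally on almost every coset of $\exp(W\op\bR X)$. It shows that $X$ annihilates the indicator function of $E$.

By symmetry the same holds for the rank one elements of $V'$. These vectors span $\fn_1$, so $E$ is null or has full measure. After composing $f$ with an automorphism we may assume the latter. By Proposition \ref{flagprop} and \S\ref{splitsect}, $f$ is smooth. \hfill\qed

\end{document}
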